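\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{ann}{Assumption}
\numberwithin{equation}{section}
\numberwithin{theo}{subsection}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zs}{\mathbb{Z}^d_*}

\begin{document}
\title{Limit theorems for the decay of passive scalars in globally and locally controlled random flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponential decay rate of the mean variance of a passive scalar in a smooth homogeneous random flow on the torus, as the diffusivity $\kappa$ tends to zero. The rate converges and shows the phase transition predicted by Haynes and Vanneste. In the globally controlled case the error is at most a power of $\kappa$. In the locally controlled case the limit is given by the moment Lyapunov function $\Lambda$, and the correction is asymptotic to $2\pi^2\Lambda''(q_*)/\log^2\kappa$, where $q_*$ minimizes $\Lambda$. We also find the exact mean-square mixing rate in every negative Sobolev norm. Both cases occur: Pierrehumbert's flow with large amplitude is globally controlled, and for an explicit Kraichnan flow the rate is $\frac12+(2\pi^2+o(1))/\log^2\kappa$.
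\end{abstract}

{\em AMS Subject Classification.} 76F25, 37H15, 60J10, 35Q49

{\em Key words and phrases.} passive scalar, enhanced dissipation, mixing rate, change of measure, phase transition

\section{Introduction}
The advection--diffusion equation describes a dye stirred by a fluid. Pierrehumbert \cite{Pi} observed numerically that in a chaotic flow the variance of the dye decays exponentially, at a rate that stays positive as the diffusivity $\kappa$ vanishes. One group of theories computes this rate from the statistics of stretching along trajectories \cite{AFOG,BF}. Other work shows that the size of the domain can matter \cite{SHC,TAO}. Using formal asymptotics for two classes of homogeneous flows, Haynes and Vanneste \cite{HV} predicted a dichotomy. Either the limit is \emph{locally controlled} by stretching, with a correction of order $1/\log^2\kappa$, or it is \emph{globally controlled} by an isolated eigenvalue, with a correction that is a power of $\kappa$.

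On the rigorous side, exponential mixing and decay rates bounded below uniformly in $\kappa$ are known for many random flows \cite{DKK,BBP,BCG,GY,CIS,LTZ}. These results build in part on \cite{BS}, and their rates are not claimed to be sharp. Estimates at high frequencies are given in \cite{BFP,DD}. Exact mixing rates for self-similar flows on $\R^d$ are found in \cite{CDG}, and an upper bound on the almost sure rate for a particular flow is proved in \cite{CC}. To our knowledge, the limiting rate on the torus and its correction have not been identified rigorously. We do this here for both classes of flows in \cite{HV}, in every dimension $d\ge2$.

The idea comes from B\"oinghoff's work \cite{Bo} on supercritical branching processes $Z$ in random environment (see also \cite{BB}). For linear fractional offspring laws, he writes the probability of $\{Z_n=1\}$ as the mean of $e^{-S_n}$ times a bounded factor, where $S$ is the associated random walk. The weight $e^{-S_n}$ is absorbed into the measure. When the new walk is centered, it is then conditioned by means of its positive harmonic function. In our problem, variance survives as long as a growing random wave vector stays small. We treat this wave vector like the population size. For $d=2$ the appropriate weight is again exactly $e^{-S_n}$, because the flow acts on directions by linear fractional maps.

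Let us introduce the model. On $\mathbb T^d=(\R/2\pi\Z)^d$ consider
\begin{equation}\label{pde}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad 0\le\kappa\le1 ,
\end{equation}
with deterministic $\theta_0\in L^2$, $\theta_0\ne0$, of mean zero. The velocity is of one of two types.
\begin{itemize}
\item[(R)] \emph{Renewing flows.} The restrictions of $u$ to the time intervals $[n,n+1)$ are i.i.d.\ and divergence free. Each spatial derivative of $u$ is bounded by a constant, and the law of $u$ is invariant under spatial translations.
\item[(K)] \emph{Kraichnan flows.} For finitely many $j\in\Z^d\setminus\{0\}$ and vectors $a_j\perp j$,
\[u=\sqrt2\sum_j a_j\big(\cos(j\cdot x)\,\dot W_j+\sin(j\cdot x)\,\dot W_j'\big),\]
with independent Brownian motions. Equation (\ref{pde}) is read in the Stratonovich sense.
\end{itemize}
Write $\Zs=\Z^d\setminus\{0\}$, $e_k=e^{ik\cdot x}$ and $\|\theta\|_s^2=\sum_{k\in\Zs}|k|^{2s}|\hat\theta(k)|^2$. The \emph{decay rate} $\gamma_\kappa$ stands for either the lower or the upper limit of
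\[-\tfrac1t\log\E\|\theta_t\|_0^2\qquad(t\to\infty).\]
Every statement about $\gamma_\kappa$ holds for both. As the norm is nonincreasing, integer times suffice.

Let $T_\kappa$ be the solution operator at time one, and put
\[p_\kappa(k,k')=\E|\langle e_{k'},T_\kappa e_k\rangle|^2,\qquad k,k'\in\Zs .\]
Translation invariance gives $\E[\langle e_{k'},T_\kappa e_k\rangle\overline{\langle e_{k'},T_\kappa e_l\rangle}]=0$ for $k\neq l$. By independence,
\begin{equation}\label{closed}
\E|\hat\theta_n(k')|^2=\sum_k|\hat\theta_0(k)|^2\,p_\kappa^n(k,k').
\end{equation}
Closed equations of this kind go back to Kraichnan \cite{Kr}. Since $T_0$ is unitary, $p:=p_0$ is the transition matrix of a Markov chain, the \emph{chain of wave vectors}.

We have $T_0\theta=\theta\circ f$, where $f$ is the inverse of the flow map at time one. Let $A_1,A_2,\dots$ be i.i.d.\ copies of $A=Df(0)^{\mathsf T}\in SL_d(\R)$. For a unit vector $v$, the associated random walk and the moment Lyapunov function are
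\[S_n=\log|A_n\cdots A_1v|,\qquad\Lambda(q)=\lim_{n\to\infty}\tfrac1n\log\E\,e^{qS_n}.\]

Section 2 contains the results. Section 3 compares the chain of wave vectors with the matrix product, and Section 4 introduces the change of measure. The theorems are proved in Sections 5 to 7.

\section{Results}
Two nondegeneracy conditions are assumed in all general statements. They are verified for both examples below.
\begin{ann}\label{a1}
The matrix $p$ is irreducible on $\Zs$.
\end{ann}
\begin{ann}\label{a2}
For some $n_0$, the law of $A_{n_0}\cdots A_1v$ is H\"older continuous in total variation as a function of $v\in\{1\le|v|\le2\}$. Moreover, for every $v\ne0$, the line through $A_n\cdots A_1v$ visits every nonempty open subset of projective space with positive probability.
\end{ann}
By Lemma \ref{lyap} below, $\Lambda$ has a unique minimum point $q_*\in(-d,0)$, and $q_*=-1$ if $d=2$. Put
\[\lambda=e^{\Lambda(q_*)}<1,\qquad\sigma^2=\Lambda''(q_*)>0,\qquad\rho=\limsup_{n\to\infty}p^n(k,k')^{1/n}.\]
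By irreducibility, neither $\rho$ nor the convergence of $\sum_nr^{-n}p^n(k,k')$ depends on $k,k'$, and $p^n(k,k)\le\rho^n$ (see \cite{VJ}).

\subsection{The globally controlled case}
We call the flow \emph{globally controlled} if
\begin{equation}\label{glob}\rho>\lambda .\end{equation}
\begin{theo}\label{thG}
Assume (\ref{glob}). Then $\rho<1$, and the equation $\Lambda(q)=\log\rho$ has two roots $q_-<q_+<0$. For every $a\in(0,1]$ with $a<(q_+-q_-)/2$,
\[\gamma_\kappa=-\log\rho+O(\kappa^a)\qquad(\kappa\to0).\]
\end{theo}
Pierrehumbert's flow on $\mathbb T^2$ equals $2b(\sin(x_2+\omega_n),0)$ on $[n,n+\frac12)$ and $2b(0,\sin(x_1+\omega_n'))$ on $[n+\frac12,n+1)$, with independent uniform phases. Call $b>0$ \emph{admissible} if the Bessel functions satisfy $J_m(bn)\ne0$ for all integers $m$ and $n\neq0$. This excludes only countably many $b$.
\begin{theo}\label{thP}
For admissible $b$, Pierrehumbert's flow satisfies Assumptions \ref{a1} and \ref{a2}. It is globally controlled for all sufficiently large admissible $b$.
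\end{theo}
In this regime variance is stored in a few low modes and leaks out of them slowly. This corresponds to the strongly supercritical case of \cite{Bo}, where the conditioned population is small at all times. Theorem \ref{thP} shows that it can happen even for a flow on the scale of the domain.

\subsection{The locally controlled case}
We call the flow \emph{locally controlled} if
\begin{equation}\label{loc}\sum_{n\ge0}\lambda^{-n}p^n(k,k)<\infty .\end{equation}
\begin{theo}\label{thL}
Assume (\ref{loc}). Then, as $\kappa\to0$,
\[\gamma_\kappa=-\Lambda(q_*)+\frac{2\pi^2\sigma^2+o(1)}{\log^2\kappa}.\]
\end{theo}
\begin{theo}\label{thK}
Consider the Kraichnan flow on $\mathbb T^2$ with $j\in\{(1,0),(0,1),(1,1),(1,-1)\}$ and $a_j=j^\perp/|j|^2$. It satisfies Assumptions \ref{a1} and \ref{a2}, has $\Lambda(q)=q+q^2/2$, and is locally controlled. Hence
\[\gamma_\kappa=\frac12+\frac{2\pi^2+o(1)}{\log^2\kappa}.\]
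\end{theo}
Here is the intuition. After the change of measure, the logarithm of the wave number behaves like a centered walk with variance $\sigma^2$. Diffusion kills it near $\frac12\log(1/\kappa)$. Condition (\ref{loc}) makes the low modes act as a second absorbing boundary. The correction is the cost of keeping the walk between the two.

\subsection{The limiting rate and the rate of mixing}
The next two results hold in all cases. This includes the borderline case, in which $\rho=\lambda$ and the series (\ref{loc}) diverges.
\begin{theo}\label{thA}
We have $\lambda\le\rho<1$ and $\lim_{\kappa\to0}\gamma_\kappa=-\log\rho$. If $\rho=\lambda$, then
\[\limsup_{\kappa\to0}\ (\gamma_\kappa+\log\lambda)\log^2\kappa\le2\pi^2\sigma^2 .\]
\end{theo}
\begin{theo}\label{thM}
Let $\kappa=0$ and $s>0$. Then
\[\lim_{n\to\infty}\tfrac1n\log\E\|\theta_n\|_{-s}^2=\max\big\{\log\rho,\ \Lambda\big(\max(-2s,q_*)\big)\big\}.\]
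\end{theo}
Thus the limiting decay rate equals the mixing rate in $H^{-s}$ for $s\ge-q_*/2$. For the flow of Theorem \ref{thK}, the mixing rate is $2s(1-s)$ for $s\le\frac12$ and $\frac12$ for $s\ge\frac12$.

\section{The chain of wave vectors}
\textbf{Remark.} As in \cite{HV}, we treat mean-square rates for homogeneous flows; both restrictions enter through (\ref{closed}). We do not determine almost sure rates. In the borderline and the globally controlled cases, we do not determine the exact size of the correction.\medskip

For a matrix $N$ and a function $F$ we write $NF(k)=\sum_{k'}N(k,k')F(k')$.
\begin{lemma}\label{est}
There are matrices $\tilde p_\kappa\ge p_\kappa$ with $\tilde p_0=p$ such that, for every $a\in\R$ and uniformly in $k$ and $\kappa$,
\begin{gather}
\sum_{k'}\tilde p_\kappa(k,k')|k'|^a\le C|k|^a,\qquad\sum_{k'}p_\kappa(k,k')|k'|^a\le\frac{C|k|^a}{1+\kappa|k|^2},\label{e1}\\
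\sum_{k'}|p_\kappa-p|(k,k')\,|k'|^a\le C\kappa|k|^{a+2}.\label{e2}
\end{gather}
Let $F(\xi)=|\xi|^q\phi(\xi/|\xi|)$, with $q$ in a bounded subset of $\mathbb C$ and $\phi$ in a bounded subset of a H\"older space. Then for some $\delta>0$, uniformly in $q$ and $\phi$,
\begin{equation}\label{e3}
|\tilde p_\kappa F(k)-\E F(Ak)|\le C|k|^{\mathrm{Re}\,q}\big(|k|^{-\delta}+\kappa^\delta\big).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Type (R).} For integers $m\ge0$ we have the energy inequality
\[\tfrac{d}{dt}\|\theta\|_m^2+2\kappa\|\theta\|_{m+1}^2\le C\|\theta\|_m^2 .\]
It shows that the propagators over times at most one are bounded on $H^m$, uniformly in $\kappa$. It also gives $\kappa\|\theta_1\|_{m+1}^2\le C\kappa\int_0^1\|\theta_t\|_{m+1}^2dt\le C\|\theta_0\|_m^2$. The adjoint equation has the same form, so by duality and interpolation both bounds hold for all real $m$. Taking $\theta_0=e_k$ gives the second part of (\ref{e1}). Duhamel's formula gives $\|(T_\kappa-T_0)e_k\|_{a/2}\le C\kappa|k|^{a/2+2}$, and (\ref{e2}) follows by Cauchy--Schwarz.

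Let $f^\kappa$ be the inverse time-one map of $dX=u\,dt+\sqrt{2\kappa}\,dB$, with an independent Brownian motion $B$. Then $T_\kappa\theta$ is the average of $\theta\circ f^\kappa$ over $B$. By Jensen's inequality,
\[p_\kappa(k,k')\le\tilde p_\kappa(k,k'):=\E|\langle e_{k'},e_k\circ f^\kappa\rangle|^2 .\]
The map $f^\kappa$ preserves volume, and its derivatives and those of its inverse are bounded by constants. This gives the first part of (\ref{e1}). Gronwall's lemma gives $\E\sup|Df^\kappa-Df|\le C\sqrt\kappa$.

\emph{Type (K).} By It\^o's formula (see e.g.\ \cite{LTZ}), $p_\kappa=\exp(L-2\kappa|k|^2)$, where
\begin{equation}\label{gen}
L\phi(k)=\sum_j(a_j\cdot k)^2\big(\phi(k+j)+\phi(k-j)-2\phi(k)\big).
\end{equation}
Let $K_t$ be the chain generated by $L$. Taylor's formula gives $L|k|^a\le C|k|^a$ for every $a$. Hence $K$ does not explode, and $\E_k|K_t|^a\le C|k|^a$ for $t\le1$. The matrix $p_\kappa$ arises from $p$ by inserting the weight $e^{-I}$, where $I=2\kappa\int_0^1|K_t|^2dt$. We use
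\[1-e^{-I}\le I,\qquad e^{-I}\le\frac1I\le\frac1{2\kappa}\int_0^1|K_t|^{-2}dt .\]
With the Markov property these give (\ref{e1}) and (\ref{e2}), for $\tilde p_\kappa:=p$. Put $f^\kappa:=f$. The first two derivatives of $f$ have moments of all orders \cite{Ku}.

\emph{Proof of (\ref{e3}).} Let $X=k'/|k|$, where $k'$ has law $\tilde p_\kappa(k,\cdot)$, and let $X'=Ak/|k|$. By Parseval's identity, Taylor's formula and homogeneity,
\[\E e^{i\zeta\cdot X}=\E\int e^{ik\cdot(f^\kappa(x+\zeta/|k|)-f^\kappa(x))}dx=\E e^{i\zeta\cdot X'}+O\big(|\zeta|^2/|k|+\sqrt\kappa\,|\zeta|\big),\]
where $dx$ is normalized. All positive and negative moments of $|X|$ and $|X'|$ are bounded. For $t\in(0,1)$, cut $F$ off smoothly to $t\le|\xi|\le1/t$ and mollify it on the scale $t^M$, with $M$ a large constant. The result $F_t$ satisfies
\[\E|F-F_t|(X)+\E|F-F_t|(X')\le Ct,\qquad\int(1+|\zeta|^2)|\hat F_t(\zeta)|\,d\zeta\le Ct^{-M'}\]
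for some $M'$. Hence $|\E F(X)-\E F(X')|\le Ct+Ct^{-M'}(|k|^{-1}+\sqrt\kappa)$. Optimize over $t$.
\end{proof}

\section{Properties of the associated random walk}
For continuous functions $\phi$ on projective space and unit vectors $v$, let $P_q\phi(v)=\E[|Av|^q\phi(Av)]$. We use the Perron--Frobenius theorem in the following form \cite{Sc}. If an irreducible positive operator on the continuous functions of a compact space has a compact power, then its spectral radius is an algebraically simple eigenvalue, with a strictly positive eigenfunction.
\begin{lemma}\label{lyap}
For real $q$ there is $h_q>0$ with $P_qh_q=e^{\Lambda(q)}h_q$ and $\int h_q=1$. Both $\Lambda$ and $h_q$ extend analytically to a neighborhood of $\R$, and $h_q$ is locally bounded in a H\"older norm. Moreover, $\Lambda''>0$ on $\R$ and $\Lambda(0)=\Lambda(-d)=0$. If $d=2$, then $\Lambda(q)=\Lambda(-2-q)$.
\end{lemma}
\begin{proof}
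By Assumption \ref{a2} and Cauchy--Schwarz, $P_q^{n_0}$ maps continuous functions boundedly into a H\"older space, locally uniformly in $q\in\mathbb C$. So it is compact. For real $q$, $P_q$ is irreducible, and $\E e^{qS_n}=P_q^n1(v)$. The first two claims follow from the theorem above and analytic perturbation theory.

Let $\chi=\partial_q\log h_q$. Consider the Markov kernel $\phi\mapsto e^{-\Lambda(q)}h_q^{-1}P_q(h_q\phi)$. It has an invariant law, which has full support. Differentiating the eigenvalue equation twice shows that $\Lambda''(q)$ is the stationary second moment of
\[\log|Av|+\chi(Av)-\chi(v)-\Lambda'(q).\]
If it vanished, then by continuity each step would multiply $|\xi|e^{\chi(\xi)}$ by the constant $e^{\Lambda'(q)}$, for every starting vector $\xi$. The laws of $A_{n_0}\cdots A_1v$ and $A_{n_0}\cdots A_1(tv)$ would then be singular for all $t>1$, contrary to Assumption \ref{a2}.

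For $M\in SL_d(\R)$, the map $v\mapsto Mv/|Mv|$ has Jacobian $|Mv|^{-d}$. Hence
\[\int|Mv|^q\,dv=\int|M^{-1}v|^{-d-q}\,dv .\]
Taking $q=-d$ gives $\Lambda(-d)=0$. For $d=2$, the matrices $M$ and $M^{-1}$ have the same singular values, which gives the symmetry.
\end{proof}

We now change the measure. Write $y=\log|k|$, $y'=\log|k'|$ and $\ell=\frac12\log(1/\kappa)$. Define
\[h(k)=|k|^{q_*}h_{q_*}(k),\qquad Q_\kappa(k,k')=\frac{p_\kappa(k,k')h(k')}{\lambda h(k)},\qquad Q=Q_0,\]
and define $\tilde Q_\kappa$ from $\tilde p_\kappa$ in the same way. These matrices inherit (\ref{e1}) and (\ref{e2}). Further, put
\[g_z(k)=e^{zy}\,\frac{h_{q_*+z}(k)}{h_{q_*}(k)},\qquad m(z)=e^{\Lambda(q_*+z)-\Lambda(q_*)}=1+\tfrac12\sigma^2z^2+O(z^3).\]
Then $g_0=1$, and $g_z$ is of order $e^{zy}$ for real $z$. By (\ref{e3}) there is a small $\delta>0$ such that, for $z$ in a complex neighborhood of $[-d,d]$,
\begin{equation}\label{semi}
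|\tilde Q_\kappa g_z-m(z)g_z|\le Ce^{y\,\mathrm{Re}\,z}\big(e^{-\delta y}+\kappa^\delta\big).
\end{equation}

\begin{lemma}\label{comp}
Let $\varphi\ge0$ be such that $h\varphi$ is bounded, and let $r>0$.

(a) If $\kappa>0$, $\inf\varphi>0$ and $Q_\kappa\varphi\le r\varphi$, then $\gamma_\kappa\ge-\log(\lambda r)$.

(b) Let $Q_\kappa\varphi\ge r\varphi$ and $\varphi(k_1)>0$. Then $\gamma_\kappa\le-\log(\lambda r)$, provided that $\kappa$ lies below a threshold depending only on $k_1$ and $\theta_0$. If $\kappa=0$ and $\varphi$ has finite support, then $\lambda r\le\rho$.
\end{lemma}
\begin{proof}
(a) By (\ref{e1}), $p_\kappa^d1\le C_\kappa|k|^{-2d}\le C_\kappa'h\varphi$. Hence $p_\kappa^{n+d}1\le C_\kappa'(\lambda r)^nh\varphi$. Now use (\ref{closed}).

(b) We have $p_\kappa^n(h\varphi)(k_1)\ge(\lambda r)^n(h\varphi)(k_1)$, which gives the last claim. Choose $k_0$ with $\hat\theta_0(k_0)\neq0$, and a path from $k_0$ to $k_1$ with positive $p$-weight. By (\ref{e2}) it has positive $p_\kappa$-weight for small $\kappa$. Use (\ref{closed}) again.
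\end{proof}

\begin{lemma}\label{green}
Let $0\le N\le CQ$ be a matrix such that $G=\sum_nN^n$ has finite entries. Let $g\ge ce^{-ay}$ for some $c,a>0$. Suppose that $\psi\ge0$, that $N\psi<\infty$, and that $N\psi\le\psi-g$ outside a finite set $B$. Then $Gg\le C(\psi+1_B)$.
\end{lemma}
\begin{proof}
Let $G_B$ be the Green matrix of $N$ restricted to $B^c$. Iterating the hypothesis gives $G_Bg\le\psi$ on $B^c$. Splitting paths at their last visit to $B$ yields
\[Gg(k)\le\psi(k)+\sum_{b\in B}G(k,b)\big(g(b)+N\psi(b)\big).\]
By (\ref{e1}), $N1_B\le Cg$. For $k\notin B$, splitting at the first visit to $B$ therefore gives
\[G(k,b)\le G_B(N1_B)(k)\,\max_{b'\in B}G(b',b)\le C\psi(k).\qedhere\]
\end{proof}
Apply the lemma with $N=Q/r$, $g=g_z$ and $\psi$ a large multiple of $g_z$. By (\ref{semi}) we obtain, for $z\in[-d,d]$,
\begin{equation}\label{res}
\sum_{n\ge0}r^{-n}Q^ng_z\le Cg_z\qquad\text{if }r>\max(\rho/\lambda,m(z)).
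\end{equation}

\section{Proof of theorems in the globally controlled case}
\subsection{Proof of Theorem \ref{thG}}
\begin{lemma}\label{pert}
Let $z<0\le z'\le-q_*$ with $z'-z=2a\le2$. Let $r>m(z')$ and $0<H\le Cg_z$.

(a) If $QH\le rH$, then $\gamma_\kappa\ge-\log(\lambda r)-O(\kappa^a)$.

(b) If $QH\ge rH$, then $\gamma_\kappa\le-\log(\lambda r)+O(\kappa^a)$. Moreover, for every $r'<r$ there is a finitely supported $\varphi\ge0$, $\varphi\neq0$, with $Q\varphi\ge r'\varphi$. In particular $\lambda r\le\rho$.
\end{lemma}
\begin{proof}
Write $g=g_{z'}$. By (\ref{e1}) and (\ref{e2}),
\[|(Q_\kappa-Q)H|\le C\min(1,\kappa e^{2y})\,g_z\le C_0\kappa^ag .\]
By (\ref{semi}) there are $c,C_1>0$ and a finite set $B$ such that, for all small $\kappa$,
\[Q_\kappa g\le(r-c)g+C_1H1_B .\]
Let $\eta>0$ be small, with $c\eta\ge C_0\kappa^a$. In case (a) we get
\[Q_\kappa(H+\eta g)\le(r+C_1\eta)(H+\eta g).\]
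In case (b) we get $Q_\kappa(H-\eta g)\ge r(H-\eta g)-C_1\eta H1_B$. Since $H\le2(H-\eta g)$ on $B$, the function $\varphi=(H-\eta g)^+$ satisfies $Q_\kappa\varphi\ge(r-2C_1\eta)\varphi$. Its support is finite because $z<z'$. Apply Lemma \ref{comp}, with $\eta=C_0\kappa^a/c$ if $\kappa>0$ and with $\eta\to0$ if $\kappa=0$.
\end{proof}
Now assume (\ref{glob}), and take any $z\in[-2,0)$ with $m(z)<\rho/\lambda$. Let $Q$ act on the Banach space of functions bounded by a multiple of $g_z$. Its spectral radius $r$ is at least $\rho/\lambda$. By (\ref{semi}), removing finitely many rows leaves an operator of norm less than $\rho/\lambda$. So $r$ exceeds the essential spectral radius.

A positive operator on a Banach lattice with this property has a nonnegative eigenvector for the eigenvalue $r$ \cite{Nu}. Thus there is $H\le Cg_z$ with $QH=rH$, and $H>0$ by irreducibility. Lemma \ref{pert}(b) with $z'=0$ shows that $r=\rho/\lambda$.

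The function $hH$ is positive, tends to zero at infinity, and satisfies $p(hH)=\rho\,hH$. As $p$ is stochastic and irreducible, the maximum principle gives $\rho<1$. By Lemma \ref{lyap}, the roots $q_\pm$ exist and lie in $(-d,0)$. Given $a$, choose
\[q_--q_*<z<0\le z'<q_+-q_*\qquad\text{with }z'-z=2a .\]
Both parts of Lemma \ref{pert} apply to the eigenfunction $H$ belonging to this $z$. \qed

\subsection{Proof of Theorem \ref{thP}}
The first shear changes $k_2$ by $m$ with probability $J_m(bk_1)^2$. The second changes $k_1$ by $m$ with probability $J_m(bk_2)^2$. For admissible $b$, either coordinate can therefore take any new value, or keep its value, when the other is nonzero. This gives Assumption \ref{a1}.

The matrix products are alternating products of lower and upper shears with entries $b\xi_1,b\xi_2,\dots$, where the $\xi_i$ are independent cosines of uniform angles. Small shears of both signs generate $SL_2(\R)$, so the second part of Assumption \ref{a2} holds.

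The product $M$ of the first three shears determines $(\xi_1,\xi_2,\xi_3)$ through rational functions whose denominators are powers of $\xi_2$. Discard the event that $|\xi_2|<t$ or that some $|\xi_i|>1-t$. It has probability $O(\sqrt t)$. On the complement, the density of $M$ is smooth, with derivatives bounded by a power of $1/t$. So for $U\in SL_2(\R)$ near the identity, the total variation distance between the laws of $M$ and $MU$ is at most $C(\sqrt t+t^{-C}\|U-I\|)$. Optimizing over $t$ gives Assumption \ref{a2} with $n_0=2$.

At $k=(1,0)$ we have $p(k,k)\ge J_0(b)^2$. The loop $(1,0)\to(0,1)\to(1,1)\to(1,0)$ gives $p^3(k,k)\ge J_1(b)^8$. Since $J_0(b)^2+J_1(b)^2\sim2/(\pi b)$, for large $b$ we get
\begin{equation}\label{rhoP}\rho\ge c\,b^{-4/3}.\end{equation}

To bound $\lambda$, start from $v=(1,0)$. The successive coordinates satisfy $x_{i+1}=x_{i-1}+b\xi_ix_i$, with $x_0=0$ and $x_1=1$. In terms of $c_i=x_{i-1}/(bx_i)$,
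\[x_{i+1}=bx_i(\xi_i+c_i),\qquad c_{i+1}=\frac1{b^2(\xi_i+c_i)} .\]
Let $\Psi(c)=1+\big||c|-1\big|^{-1/4}$. We claim that, uniformly in $b\ge2$ and $c$,
\begin{equation}\label{psi}
\E\big[|\xi+c|^{-3/4}\,\Psi(c')\big]\le C\Psi(c),\qquad c'=\frac1{b^2(\xi+c)} .
\end{equation}
Put $\varepsilon=\big||c|-1\big|$. The density of $\xi$ is $\pi^{-1}(1-\xi^2)^{-1/2}$, so $\E|\xi+c|^{-3/4}\le C\Psi(c)$. This settles the part of (\ref{psi}) where $|c'|\notin[\frac12,2]$.

On the remaining set, $|\xi+c|$ is of order $b^{-2}$. There the density has $L^{3/2}$-norm at most $Cb^{-4/3}(\varepsilon+b^{-2})^{-1/2}$, and $\Psi(c')$ has $L^3$-norm at most $Cb^{-2/3}$. By H\"older's inequality this part is at most
\[Cb^{-1/2}(\varepsilon+b^{-2})^{-1/2}\le C\varepsilon^{-1/4}.\]
This proves (\ref{psi}). Iterating it gives $\E|x_{2n+1}|^{-3/4}\le2(Cb^{-3/4})^{2n}$. Hence $\lambda\le e^{\Lambda(-3/4)}\le C^2b^{-3/2}$. By (\ref{rhoP}), $\rho>\lambda$ for large $b$. \qed

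\section{Proof of theorems in the locally controlled case}
Until the end of the proof of Theorem \ref{thL} we assume $\rho\le\lambda$. If (\ref{loc}) holds, put $N=Q$. Otherwise fix $o\in\Zs$, and let $N$ be $Q$ with the column $o$ replaced by zero.

In both cases $G=\sum_nN^n$ has finite entries. In the second case, the total $Q$-weight of the first returns to $o$ is at most one, since otherwise $\rho>\lambda$. By irreducibility, each entry of $G$ is at most one plus a multiple of this weight.

Put $w=g_{-\delta/2}$ and $\psi=(1-w)^+\le1-w+w^2$. By (\ref{e1}) and (\ref{semi}),
\[Q\psi\le1-m(-\delta/2)w+o(w)\qquad(y\to\infty).\]
Since $m(-\delta/2)>1$, we have $N\psi\le\psi-cw$ outside a finite set. By Lemma \ref{green},
\begin{equation}\label{Gamma}\Gamma:=Gw\ \text{ is bounded},\qquad(N-1)\Gamma=-w .\end{equation}

The remainder $R_z=Ng_z-m(z)g_z$ is analytic in $z$ and real for real $z$. By (\ref{semi}) and $Q(\cdot,o)\le Cw$, it is $O(w)$ uniformly for $z$ near $0$. Let $Y=\partial_zg_z|_{z=0}=y+O(1)$. As $m'(0)=0$, we have $(N-1)Y=R_0'=O(w)$. Therefore
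\[D:=GR_0'\ \text{ is bounded},\qquad V:=Y+D=\lim_{n\to\infty}N^nY\ \text{ satisfies }NV=V .\]
Since $Y\ge-Cw$ and $N^nw\to0$, we have $V\ge0$. Under (\ref{loc}), irreducibility gives $V>0$. The function $V$ takes the place of the renewal function in \cite{Bo}. We bend it into a sine profile, a device familiar from fronts with a cutoff \cite{BD}.

For real $t$ and $\tau$ near $0$ we have $\mathrm{Im}\,m(t+i\tau)/\tau=\sigma^2t+O(t^2+\tau^2)$. By the implicit function theorem there is $z(\tau)=i\tau+O(\tau^2)$, with imaginary part $\tau$, such that
\[r_\tau:=m(z(\tau))=1-\tfrac12\sigma^2\tau^2+o(\tau^2)\quad\text{is real}.\]
Put $s_\tau=\tau^{-1}\mathrm{Im}\,g_{z(\tau)}$. Then $s_\tau\to Y$ pointwise as $\tau\to0$, and
\begin{equation}\label{sine}
s_\tau=\frac{\sin\tau y}\tau+O(1)\quad(\tau y\le2\pi),\qquad|s_\tau|\le\frac C\tau e^{C\tau^2y}\quad(\text{all }y).
\end{equation}
Cauchy's estimates give $(N-r_\tau)s_\tau=\tau^{-1}\mathrm{Im}\,R_{z(\tau)}=R_0'+O(\tau^2w)$. Since $(N-1)D=-R_0'$ and $D$ is bounded, the function $\Phi_\tau=s_\tau+D$ satisfies
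\begin{equation}\label{resid}(N-r_\tau)\Phi_\tau=O(\tau^2)\qquad\text{uniformly on }\Zs .\end{equation}
From now on we write $x=\tau y$ and fix a small $\eta>0$. Constants may depend on $\eta$.

\begin{lemma}\label{trial}
There is a constant $M$ such that, for small $\tau$ and $x\le3\pi/2$, the functions $\Phi^\pm=\Phi_\tau\pm\eta\Phi_{\tau/2}\mp M\tau^2\Gamma$ satisfy
\[\pm(N-r_\tau)\Phi^\pm\ge\tau^2,\qquad\Phi^\pm=\frac2\tau\sin\frac x2\Big(\cos\frac x2\pm\eta\Big)+O(1).\]
Moreover, $\Phi^\pm\to(1\pm\eta)V$ pointwise as $\tau\to0$.
\end{lemma}
\begin{proof}
By (\ref{Gamma}) and (\ref{resid}),
\[\pm(N-r_\tau)\Phi^\pm=\eta(r_{\tau/2}-r_\tau)\Phi_{\tau/2}+M\tau^2w+O(\tau^2)+O(M\tau^4).\]
Here $r_{\tau/2}-r_\tau\sim\frac38\sigma^2\tau^2$, and $\Phi_{\tau/2}\ge cy-C$ for $x\le3\pi/2$. So the right side is at least $\tau^2(c\eta y-C+Mw-CM\tau^2)$, with $C$ independent of $M$. Choose $M$ large and then $\tau$ small. The other claims follow from (\ref{sine}) and $s_\tau\to Y$.
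\end{proof}
We shall truncate these functions. The error is controlled by the following consequence of (\ref{e1}), valid for $x\le2\pi$ and $t\ge0$:
\begin{equation}\label{tail}
\sum_{k':\,y'\ge y+t}\tilde Q_\kappa(k,k')\,\tau^{-1}e^{C\tau^2y'}\le C'\tau^{-1}e^{-t}.
\end{equation}

\begin{lemma}\label{lower}
If $\rho\le\lambda$, then for every $r<1$ there is a finitely supported $\varphi\ge0$, $\varphi\ne0$, with $Q\varphi\ge r\varphi$. Consequently $\rho=\lambda$. Furthermore,
\[\gamma_\kappa\le-\log\lambda+\frac{2\pi^2\sigma^2+o(1)}{\log^2\kappa}.\]
\end{lemma}
\begin{proof}
Let $x_\eta=2\arccos(-\eta)=\pi+O(\eta)$ and $\varphi=\max(\Phi^+,0)\,1_{\{x\le x_\eta+2\eta\}}$. For small $\tau$, $\varphi$ vanishes unless $x\le x_\eta+\eta$. It is positive at any fixed $k_1$ with $V(k_1)>0$. Where $\varphi>0$, Lemma \ref{trial} and (\ref{tail}) give
\[Q\varphi\ge N\varphi\ge N\Phi^+-C\tau^{-1}e^{-\eta/\tau}\ge r_\tau\varphi+\tfrac12\tau^2 .\]
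Since $r_\tau\to1$, the first two claims follow from Lemma \ref{comp}(b).

For $\kappa>0$ choose $\tau=(x_\eta+2\eta)/((1-\eta)\ell)$. On the support of $\varphi$ we have $\kappa e^{2y}\le\kappa^\eta$. By (\ref{e2}), $|(Q_\kappa-Q)\varphi|\le C\kappa^\eta/\tau=o(\tau^2)$ there. Hence $Q_\kappa\varphi\ge r_\tau\varphi$, and $\gamma_\kappa\le-\log\lambda-\log r_\tau$. Finally, $-\log r_\tau\sim\frac12\sigma^2\tau^2$, and $\tau\ell\to\pi$ as $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thL}}
Condition (\ref{loc}) implies $\rho\le\lambda$, so the upper bound is Lemma \ref{lower}. For the lower bound we have $N=Q$ and $V>0$. Put
\[\tau=\frac{\pi-4\eta}{(1+2\eta)\ell}.\]
Near $y=\ell$ the matrices $Q_\kappa$ and $Q$ are not close, and we know of no regularity of $D$ and $\Gamma$. There we replace $\Phi^-$ by
\[\Xi=s_\tau-\eta s_{\tau/2}+\frac\eta\tau\,\mathrm{Im}\big(e^{i\pi/4}\,\overline{g_{z(\tau)}}\big),\]
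to which (\ref{semi}) applies. For $x\le\pi$,
\begin{equation}\label{cross}\Xi=\Phi^-+\frac\eta\tau\sin\Big(\frac\pi4-x\Big)+O(1).\end{equation}
For $\pi/8\le x\le\pi$ the function $s_{\tau/2}$ is at least $c/\tau$, and $e^{-\delta y}$ is at most a positive power of $\kappa$. So (\ref{semi}) gives, in this range and for small $\kappa$,
\begin{equation}\label{Xi}
(\tilde Q_\kappa-r_\tau)\Xi=-\eta(r_{\tau/2}-r_\tau)s_{\tau/2}+O(\kappa^c)\le-\tau^2 .
\end{equation}
Define
\[\varphi=\min(\Phi^-,\Xi)\quad\text{if }y\le(1+2\eta)\ell,\qquad\varphi=1\quad\text{otherwise}.\]
The first range is $x\le\pi-4\eta$. On it, $\Phi^-\ge cy-C$ by Lemma \ref{trial}, and $\Phi^-\to(1-\eta)V>0$ on finite sets. Also $\Xi\ge c/\tau$ on it, by (\ref{cross}). Hence $c\le\varphi\le C/\tau$ everywhere. By (\ref{cross}), $\Phi^-<\Xi$ for $x\le\pi/8$, and $\Xi<\Phi^-$ for $\pi/2\le x\le\pi$.

We check that $Q_\kappa\varphi\le r_\tau\varphi$ at every $k$, for small $\kappa$.
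\begin{enumerate}
\item Let $y\ge(1+\eta)\ell$. Then (\ref{e1}) gives $Q_\kappa\varphi\le C\kappa^\eta/\tau\le r_\tau\varphi$.
\item Let $y<(1+\eta)\ell$ and $\varphi(k)=\Phi^-(k)$. Then $x\le\pi/2$, so $y\le2\ell/3$. By (\ref{e2}), (\ref{tail}) and Lemma \ref{trial},
\[Q_\kappa\varphi\le Q\Phi^-+C\tau^{-1}(\kappa^{1/3}+e^{-\eta\ell})\le r_\tau\varphi .\]
\item Let $y<(1+\eta)\ell$ and $\varphi(k)=\Xi(k)$. Then $x\ge\pi/8$. As $\varphi\ge0$, (\ref{tail}) and (\ref{Xi}) give
\[Q_\kappa\varphi\le\tilde Q_\kappa\varphi\le\tilde Q_\kappa\Xi+C\tau^{-1}e^{-\eta\ell}\le r_\tau\varphi .\]
\end{enumerate}
Lemma \ref{comp}(a) yields $\gamma_\kappa\ge-\log\lambda-\log r_\tau$. Let $\kappa\to0$ and then $\eta\to0$. \qed

\subsection{Proof of Theorem \ref{thK}}
By (\ref{gen}), the chain can move by $\pm(1,0)$ when $k_2\ne0$ and by $\pm(0,1)$ when $k_1\neq0$. So it is irreducible. The vector $Av$ has the law at time one of the diffusion started at $v$ with generator $\sum_j(a_j\cdot\xi)^2(j\cdot\nabla)^2$. In the coordinates $\xi=e^y(\cos\vartheta,\sin\vartheta)$ this generator equals
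\[\tfrac12\partial_y^2+\partial_y+\tfrac32\partial_\vartheta^2 .\]
Thus Assumption \ref{a2} holds and $\Lambda(q)=q+q^2/2$. In particular $\lambda=e^{-1/2}$ and $\sigma^2=1$.

It remains to prove (\ref{loc}). We derive it from the following Hardy inequality for finitely supported real $\phi$ on $\Z^2_*$, where $o=(1,0)$:
\begin{equation}\label{hardy}
\langle\phi,-L\phi\rangle=\sum_j\sum_k(a_j\cdot k)^2\big(\phi(k+j)-\phi(k)\big)^2\ \ge\ \tfrac12\sum_k\phi(k)^2+\tfrac1{24}\phi(o)^2 .
\end{equation}
The operator $L$ is symmetric, and the chain corresponds to its Friedrichs extension. So (\ref{hardy}) implies $-L\ge\frac12$ and
\[\int_0^\infty e^{t/2}e^{tL}(o,o)\,dt\le24 .\]
The integrand is nonincreasing by the spectral theorem, and (\ref{loc}) follows.

To prove (\ref{hardy}), put, for $k'=k\pm j$,
\[R(k,k')=\frac{3|k|^2+|k'|^2+8-3|j|^2}{|k|^2+3|k'|^2+8-3|j|^2}=\frac1{R(k',k)}>0 .\]
On each edge we use
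\[(\phi(k)-\phi(k'))^2\ge(1-R(k,k'))\phi(k)^2+(1-R(k',k))\phi(k')^2 .\]
This bounds the form from below by $\sum_kU(k)\phi(k)^2$, where
\[U(k)=\sum_j(a_j\cdot k)^2\big(2-R(k,k+j)-R(k,k-j)\big).\]
Let $c_j$ and $s_j$ be the cosine and sine of the angle between $j$ and $k$, and put
\[t=\frac{|k|^2}{|k|^2+2}\in[\tfrac13,1),\qquad\beta_j=\tfrac98|j|^2\,t(1-t).\]
Adding the two fractions for each $j$ gives
\[U(k)=t\sum_js_j^2\,\frac{1-3tc_j^2}{1-\beta_jc_j^2}.\]
Group the four vectors into the two orthogonal pairs. A pair with parameters $c,s,\beta$ contributes
\[t\Big[1-(3t-\beta)\,s^2c^2\Big(\frac1{1-\beta c^2}+\frac1{1-\beta s^2}\Big)\Big]\ \ge\ t\big[1-s^2c^2\,F(\beta)\big],\]
where
\[F(\beta)=\frac{(3t-\beta)(2-\beta)}{1-\beta}=6t+\frac{\beta(3t-2+\beta)}{1-\beta}.\]
The values of $s^2c^2$ for the two pairs add up to $\frac14$. Hence $U\ge\frac12$ follows once we show $F(\beta)\le8-2/t$. This means
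\begin{equation}\label{last}
\frac{\beta(3t-2+\beta)}{1-\beta}\le\frac{2(3t-1)(1-t)}t\qquad\text{for }0\le\beta\le\bar\beta:=\tfrac94t(1-t).
\end{equation}
Since $0\le3t-1\le2$, we have $3t-2+\beta\le(3t-1)(1+\beta)/2$. So it suffices that $t^2(1+\bar\beta)\le\frac{16}9(1-\bar\beta)$, that is,
\[(4t-3t^2)+\tfrac94t^3(1-t)\le\tfrac{16}9 .\]
The left side is at most $\frac43+\frac14$, which proves (\ref{last}). Finally, direct substitution gives $U(o)=\frac59>\frac12+\frac1{24}$. This proves (\ref{hardy}), and Theorem \ref{thL} gives the expansion. \qed

\section{Proof of theorems on the limiting rate and the rate of mixing}
\subsection{Proof of Theorem \ref{thA}}
Lemma \ref{lower} shows that $\rho\ge\lambda$. If $\rho>\lambda$, the claims follow from Theorem \ref{thG}.

Let $\rho=\lambda$. The upper bound on $\gamma_\kappa$ is again Lemma \ref{lower}. For $r>1$, choose $z\in[-2,0)$ with $m(z)<r$. By (\ref{res}), the function $H=\sum_nr^{-n}Q^ng_z$ satisfies $0<H\le Cg_z$ and $QH\le rH$. Lemma \ref{pert}(a) with $z'=0$ gives $\liminf_{\kappa\to0}\gamma_\kappa\ge-\log(\lambda r)$. Let $r\downarrow1$. \qed

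\subsection{Proof of Theorem \ref{thM}}
Put $F(k)=|k|^{-2s}$, $q=\max(-2s,q_*)$ and $z=q-q_*\ge0$. By (\ref{closed}),
\[\E\|\theta_n\|_{-s}^2=\sum_k|\hat\theta_0(k)|^2\,p^nF(k).\]
We have $F\le Chg_z$, and $hg_z$ is bounded. So (\ref{res}) gives $p^nF\le C(\lambda r)^n$ for every $r>\max(\rho/\lambda,m(z))$. Since $\lambda m(z)=e^{\Lambda(q)}$, this is the upper bound.

For the lower bound, suppose that $0\le\varphi\le CF/h$, $\varphi\ne0$, and $Q\varphi\ge r\varphi$. Then $p^nF(k_1)\ge c(\lambda r)^n$ for some $k_1$. By irreducibility, the lower limit in the theorem is at least $\log(\lambda r)$. Lemmas \ref{pert}(b) and \ref{lower} provide finitely supported $\varphi$ with $\lambda r$ arbitrarily close to $\rho$. This settles the case $z=0$, because $\rho\ge\lambda$.

If $z>0$, then $F/h$ is of order $g_z$. Take $1<r<m(z)$ and $\varphi=(g_z-M)^+$. By (\ref{semi}), as $y\to\infty$ and uniformly in $M>0$,
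\[(Q-r)(g_z-M)=(m(z)-r+o(1))\,g_z+M(r-1+o(1)).\]
For large $M$ this is positive on the support of $\varphi$. Hence $Q\varphi\ge r\varphi$. Let $r\uparrow m(z)$. \qed

\end{document}
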